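\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{\bf Optimal estimation for dense linear systems\\ and matrix functions from entry queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Motivated by local solvers for linear systems, we ask how many entries of a dense symmetric $d\times d$ matrix $A$ must be read to estimate a bilinear form $u^Tf(A)v$, when nothing is known about $A$ except a set containing its spectrum. We show that the optimal error goes through infinitely many phase transitions, located at $d, d^{3/2}, d^{5/3},\ldots$ queries. Between $d^{2-1/j}$ and $d^{2-1/(j+1)}$ queries, it converges exactly to the error of the best polynomial approximation of $f$ of degree $2j$. The upper bound is attained by an unbiased estimator whose running time matches its query count, and the lower bound holds for all adaptive randomized algorithms. In particular, a linear functional of the solution of any well-conditioned dense system can be estimated to fixed accuracy in time $d^{2-c}$, and we determine the optimal exponent. We also obtain the exponents for single coordinates and single entries.
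\end{abstract}

\section{Introduction}

Many computations with a large matrix $A$ call for only one number of the form $u^Tf(A)v$. Examples are a coordinate of the solution of a linear system, the optimal value of a quadratic program and an entry of a matrix exponential. See \cite{gm10} for the classical methods, which are based on matrix--vector products, and \cite{dem26} for the number of such products needed to solve a linear system. For a dense $d\times d$ matrix, however, a single product already reads all $d^2$ entries.

Several lines of work avoid reading the whole matrix. Random walk estimators go back to von Neumann and Ulam \citep{fl50}. \cite{akp19} asked which linear systems can be solved in sublinear time. They gave a local solver for symmetric diagonally dominant systems, and showed that general positive definite systems require polynomially many probes of the right-hand side. \cite{kwy25} extended the solver to asymmetric diagonally dominant systems. Quantum-inspired algorithms need no dominance, but their cost involves the fourth power of the Frobenius norm \citep{bt24}, which is of order $d^2$ for a well-conditioned matrix. For sampling from the solution, a nearly quadratic cost is in fact necessary \citep{chko26}. \cite{ms24} posed the problem of finding the query complexity of one entry of $f(A)$. For matrices with $s$ nonzero entries per row and functions of approximate degree $k$, they proved a classical upper bound $O(s^{k-1})$ and a lower bound of roughly $(s/2)^{(k-1)/6}$. When $s=d$, the upper bound is trivial for $k\ge3$, and the lower bound does not apply because its instances have dimension much larger than $s$.

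The goal of this paper is to settle the dense case. We assume only that the spectrum of $A$ lies in a fixed set $K$, and we count the entries that an algorithm reads. For a fixed function and a fixed accuracy, we know of no earlier determination of the exponent, and of no superlinear lower bound against adaptive algorithms.

We will show that, up to logarithmic factors, $d^{2-1/j}$ queries are worth exactly a polynomial of degree $2j$. The degree increases by one for each of $u,v$ that is a standard basis vector. As an illustration, let $I\preceq A\preceq 9I$ and $\|b\|_2\le1$. A coordinate of $A^{-1}b$ can then be estimated to within $0.01$ with $d^{5/3}$ queries and operations, up to logarithmic factors, and no algorithm achieves a smaller exponent.

The estimator expands a polynomial in $A$ and replaces its factors by independent unbiased estimates. This device was used for quadratic forms in an inverse covariance matrix by \cite{kv18} and \cite{fwz19}. Our factors are randomly sparsified iterates, as in \cite{lw17} and \cite{bggs21}. The new step is to sparsify $Ax$ without computing it, by a variant of precision sampling \citep{ako11}. The lower bound starts from the duality between polynomial approximation and moment matching \citep{lns99}, which \cite{ms24} applied to matrix functions. We spread a small dual witness over many weak random components and exchange them one at a time, in the spirit of \cite{rt19} and \cite{bs21}. Adaptivity is controlled by a form of the Fourier growth bounds for decision trees \citep{tal20,ssw21} that applies to an arbitrary family of monomials. Its proof uses the martingale recursion of \cite{gtw21}.

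Section~\ref{sec:prelim} gives the setup and two examples. Section~\ref{sec:main} presents the estimator, the lower bound and their consequences. All proofs are collected in Section~\ref{sec:proofs}.

\medskip\noindent\textbf{Notation.} We write $[n]=\{1,\ldots,n\}$ and $\{e_i\}$ for the standard basis. The Euclidean norm is $\|\cdot\|_2$, the spectral norm is $\|\cdot\|$, and $\oplus$ denotes a direct sum. For a polynomial $p(x)=\sum_\ell c_\ell x^\ell$, let $\|p\|_1=\sum_\ell|c_\ell|$. The symbols $\lesssim$ and $\gtrsim$ hide constants that do not depend on the dimension, and $\widetilde\Theta$ also hides powers of $\log d$. The letter $C$ denotes an absolute constant that may change from line to line.

\section{Preliminaries and examples}\label{sec:prelim}

Let $K\subset\RR$ be a finite union of compact intervals of positive length, and let $f:K\to\RR$ be continuous. Both are fixed while $d\to\infty$. An input consists of a symmetric matrix $A\in\RR^{d\times d}$ with spectrum in $K$, and two vectors with $\|u\|_2,\|v\|_2\le1$. The algorithm is given $u$ and $v$. It may query entries of $A$, choosing each query at random and in light of the earlier answers. We distinguish three problems by the number $r$ of vectors that are standard basis vectors:
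\[
r=0:\ \ u^Tf(A)v,\qquad\quad r=1:\ \ e_i^Tf(A)v,\qquad\quad r=2:\ \ e_i^Tf(A)e_{i'}.
\]
Let $Q_r(\eps)$ be the smallest number of queries with which some algorithm has error at most $\eps$ with probability at least $2/3$ on every input. The minimax error with $m$ queries is
\[
\eps_r^*(m)=\inf\{\eps>0: Q_r(\eps)\le m\}.
\]
Running times count arithmetic operations and uniform random draws at unit cost. Our results are expressed through the best approximation errors
\[
E_k=E_k(f;K)=\min_{\deg p\le k}\ \max_{x\in K}|f(x)-p(x)|.
\]

Randomization is indispensable. Take $f(x)=x$, $K=[-1,1]$ and $u=v=d^{-1/2}(1,\ldots,1)^T$, and answer $m$ deterministic queries by zero. The entries not determined by these answers may all equal $1/d$ or all equal $-1/d$, so the worst-case error is at least $1-2m/d^2$.

\subsection{Positive definite systems and quadratic programs}

Let $I\preceq A\preceq\kappa I$ with $\kappa>1$, and let $f(x)=1/x$. The case $r=1$ asks for a coordinate of the solution of $Ax=b$, and $r=2$ asks for an entry of $A^{-1}$. The case $u=v=b$ asks for
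\[
b^TA^{-1}b=\max_x\,(2b^Tx-x^TAx),
\]
the value of a quadratic program. A classical formula of Chebyshev \citep[Chapter II]{ach56} gives
\begin{equation}\label{eq:cheb}
E_k\big(1/x;[1,\kappa]\big)=\frac{\kappa-1}{2\kappa}\Big(\frac{\sqrt\kappa-1}{\sqrt\kappa+1}\Big)^k.
\end{equation}

\subsection{General linear systems}\label{sec:general}

Let $A$ be any real matrix with singular values in $[1,\kappa]$. Then
\[
u^TA^{-1}b=\begin{pmatrix}0\\u\end{pmatrix}^T\begin{pmatrix}0&A\\A^T&0\end{pmatrix}^{-1}\begin{pmatrix}b\\0\end{pmatrix},
\]
and the symmetric matrix being inverted has spectrum in $K_\kappa=[-\kappa,-1]\cup[1,\kappa]$. Conversely, a symmetric matrix with spectrum in $K_\kappa$ has singular values in $[1,\kappa]$. Up to doubling the dimension, general systems are thus the case $f(x)=1/x$, $K=K_\kappa$.

A best approximant of degree at most $2j$ may be taken of the form $x\psi(x^2)$ with $\deg\psi\le j-1$. Its error at $x$ is $|1-y\psi(y)|/\sqrt y$, where $y=x^2\in[1,\kappa^2]$. The extremal property of Chebyshev polynomials therefore yields
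\begin{equation}\label{eq:indef}
\frac1{\kappa T_j}\le E_{2j}(1/x;K_\kappa)\le\frac1{T_j},\qquad T_j=\cosh\Big(j\log\frac{\kappa+1}{\kappa-1}\Big).
\end{equation}

\section{Minimax estimation of the bilinear form}\label{sec:main}

We construct the estimator in Section~\ref{sec:upper} and show its optimality in Section~\ref{sec:lower}. Section~\ref{sec:lift} states the general result behind the lower bound, and Section~\ref{sec:systems} returns to linear systems.

\subsection{An estimator based on sparse unbiased products}\label{sec:upper}

By rescaling, assume $\|A\|\le1$. A vector with $t$ nonzero coordinates can be multiplied by $A$ with $td$ queries. Given $x$, we therefore look for a sparse unbiased estimate $\cS(x)$ of $Ax$. Then $A\cS(x)$ estimates $A^2x$, and we advance two powers while adding noise only once.

Let $\|x\|_2=1$, and let $z=(Ax)_i$ for a fixed row $i$. Ideally we would keep this coordinate with probability of order $tz^2+t/d$. Since $z$ is unknown, we estimate it with growing precision, and we abandon the row early when it looks unimportant.

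Fix $\tau\ge1$, and set $L=\lceil\log_2d\rceil+1$ and $t=\lceil4L\tau\rceil$. If $t\ge d$, let $\cS(x)=Ax$. Otherwise let $n_s=2^st$, and let $S$ be the least integer with $n_S\ge d$. For $0\le s\le S$, let $\hat z_s$ be the average of $n_s$ fresh copies of $A_{ik}/x_k$, where the index $k$ is drawn with probability $x_k^2$. Draw an independent uniform variable $U\in(0,1)$ and put
\begin{equation}\label{eq:sparse}
\pi_{-1}=1,\qquad \pi_s=\min\Big\{\pi_{s-1},\ t\Big(\hat z_s^2+\frac1{n_s}\Big)\Big\},\qquad \cS(x)_i=\frac z{\pi_S}\,\mathbf 1\{U\le\pi_S\}.
\end{equation}
As $\pi_s$ is nonincreasing, $\hat z_s$ has to be computed only if $U\le\pi_{s-1}$. The full row is read, to find $z$, only if $U\le\pi_S$. Different rows use independent randomness. For general $x\neq0$ we set $\cS(x)=\|x\|_2\,\cS(x/\|x\|_2)$, and $\cS(0)=0$.

\begin{prop}\label{prop:sparse}
Let $d\ge2$, $\|A\|\le1$ and $\tau\ge1$. For every $x\in\RR^d$,
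\[
\EE\cS(x)=Ax,\qquad \cov\cS(x)\preceq\tau^{-1}\|x\|_2^2\,I.
\]
Computing $\cS(x)$ and $A\cS(x)$ takes at most $C\tau d\log^2d$ queries and operations in expectation.
\end{prop}

For a polynomial $p(x)=\sum_{\ell=0}^{2j}c_\ell x^\ell$, we estimate $u^Tp(A)v$ by
\begin{equation}\label{eq:est}
\hat\theta=\sum_{\ell=0}^{2j}c_\ell\,u^Tx^{(\ell)},\qquad x^{(0)}=v,\quad x^{(2i+1)}=\cS(x^{(2i)}),\quad x^{(2i+2)}=Ax^{(2i+1)},
\end{equation}
with fresh randomness in each call to $\cS$.

\begin{thm}\label{thm:upper}
Let $j\ge1$ be an integer.
\begin{itemize}
\item[(a)] Suppose $\|A\|\le1$, $\deg p\le2j$ and $0<\eps\le\|p\|_1$. Set $\tau=2d\big(12j\|p\|_1^2/(\eps^2d)\big)^{1/j}$. With probability at least $5/6$, the estimator \eqref{eq:est} satisfies $|\hat\theta-u^Tp(A)v|\le\eps$ and is computed within
\[
C\,j\,d^{2-1/j}\big(\|p\|_1/\eps\big)^{2/j}\log^2d
\]
queries and operations.
\item[(b)] For $r\in\{0,1,2\}$ and fixed $\eps>E_{2j+r}$, we have $Q_r(\eps)\lesssim d^{2-1/j}\log^2d$. The running time obeys the same bound.
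\end{itemize}
\end{thm}

\subsection{Lower bounds and phase transitions}\label{sec:lower}

The next theorem shows that neither the exponent nor the accuracy threshold in Theorem~\ref{thm:upper} can be improved.

\begin{thm}\label{thm:lower}
Let $j\ge1$ be an integer, and let $d$ be sufficiently large.
\begin{itemize}
\item[(a)] Let $r\in\{0,1,2\}$, and assume that $K$ is an interval if $r\ge1$. For fixed $0<\eps<E_{2j-2+r}$,
\[
Q_r(\eps)\gtrsim d^{2-1/j}/\log^{11}d.
\]
For $r=0$, the bound remains true when the inputs are restricted to $u=v$.
\item[(b)] If $E_{2j-2}>0$, there is a constant $c>0$ such that, uniformly over $d^{-1/2}\le\eps\le c$,
\[
Q_0(\eps)\gtrsim d^{2-1/j}\eps^{-2/j}/\log^{11}d.
\]
\end{itemize}
\end{thm}

Suppose that $2-1/j<\alpha<2-1/(j+1)$. By Theorem~\ref{thm:upper}(b), every accuracy above $E_{2j+r}$ is attainable with $d^\alpha$ queries. By Theorem~\ref{thm:lower}(a), applied with $j+1$, no accuracy below it is. Moreover, a polynomial of degree $2j-1$ or $2j$ has $E_{2j-2}>0$, so Theorems~\ref{thm:upper}(a) and~\ref{thm:lower}(b) both apply to it. Since $Q_0(\eps)$ is nonincreasing in $\eps$ and at most $d^2$, we arrive at the following conclusions.

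\begin{cor}\label{cor:main}
Let $r\in\{0,1,2\}$, and assume that $K$ is an interval if $r\ge1$.
\begin{itemize}
\item[(a)] If $j\ge1$ and $E_{2j+r}<\eps<E_{2j-2+r}$, then $Q_r(\eps)=\widetilde\Theta(d^{2-1/j})$.
\item[(b)] If $1<\alpha<2$ and $1/(2-\alpha)$ is not an integer, then
\[
\lim_{d\to\infty}\eps_r^*(d^\alpha)=E_{2j+r}(f;K),\qquad j=\Big\lfloor\frac1{2-\alpha}\Big\rfloor.
\]
\item[(c)] Let $f$ be a polynomial of degree $k\ge1$, and let $j=\lceil k/2\rceil$. For some $c>0$, uniformly over $0<\eps\le c$,
\[
Q_0(\eps)=\widetilde\Theta\big(\min\{d^2,\ d^{2-1/j}\eps^{-2/j}\}\big).
\]
\end{itemize}
\end{cor}

\noindent\textbf{Remark 1.} A simpler scheme sparsifies the known iterate before every multiplication, by the sampling step of \cite{bggs21}. The variance recursion of Section~\ref{sec:pfupper} then gives the exponent $2-1/k$ in degree $k$. For $k\ge2$ this is worse than the optimal exponent $2-1/\lceil k/2\rceil$.

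\medskip\noindent\textbf{Remark 2.} In our hard instances, all entries that are not revealed for free have the same absolute value. Sampling entries or rows with probability proportional to their squared size can thus be simulated without queries. Theorem~\ref{thm:lower} therefore also holds with the sampling access used by quantum-inspired algorithms.

\medskip\noindent\textbf{Remark 3.} We have not determined the power of $\log d$. Nor have we determined the exponent when $\eps$ equals one of the thresholds $E_{2j+r}$. For $r\ge1$ and disconnected $K$, we prove only the upper bound.

\subsection{A general indistinguishability result}\label{sec:lift}

Theorem~\ref{thm:lower} rests on a result that does not involve $f$. If the first $2j-1$ cross moments of two vectors vanish, then a small instance can be embedded in a high dimension in a way that hides the relative sign of the vectors.

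\begin{prop}\label{prop:lift}
Fix $j\ge1$, $\eta>0$, a symmetric matrix $X\in\RR^{q\times q}$ and vectors $h,g\in\RR^q$ with
\begin{equation}\label{eq:moments}
h^TX^\ell g=0,\qquad 0\le\ell\le2j-2.
\end{equation}
For $n^{-1/2}\le\delta\le1$, there are a random symmetric matrix $B\in\RR^{n\times n}$ and random vectors $\hat h$ and $\hat g=\delta\bar g+w$ in $\RR^n$ for which the following hold as $n\to\infty$, uniformly in $\delta$.
\begin{itemize}
\item[(a)] With probability $1-o(1)$, there are an orthogonal matrix $O$ and a symmetric matrix $X'$, all of whose eigenvalues are eigenvalues of $X$, such that
\[
\max\big\{\|O^TBO-X\oplus X'\|,\ \|O^T\hat h-h\oplus0\|_2,\ \|O^T\bar g-g\oplus0\|_2,\ \|w\|_2\big\}\le\eta.
\]
\item[(b)] If $z$ is a function of $(B,\hat h)$ with $\|z\|_2\le1$, then $\sqrt n\,z^Tw\to0$ in probability.
\item[(c)] Consider an algorithm that receives two vectors and adaptively queries at most
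\[
n^2(n\delta^2)^{-1/j}/\log^{11}n
\]
entries of a matrix. The laws of its output on $(B,\hat h,\hat g)$ and on $(B,\hat h,-\hat g)$ are at total variation distance $o(1)$.
\end{itemize}
\end{prop}

\subsection{Optimal rates for linear systems}\label{sec:systems}

We now combine Corollary~\ref{cor:main} with the examples of Section~\ref{sec:prelim}.

\begin{cor}\label{cor:systems}
Fix $\kappa>1$, and let $f(x)=1/x$.
\begin{itemize}
\item[(a)] Suppose $I\preceq A\preceq\kappa I$. For fixed $\eps>0$, put
\[
k^*=\log\Big(\frac{\kappa-1}{2\kappa\eps}\Big)\Big/\log\Big(\frac{\sqrt\kappa+1}{\sqrt\kappa-1}\Big).
\]
If $(k^*-r)/2$ is positive and not an integer, then the optimal query count and the optimal running time are both $\widetilde\Theta(d^{2-1/j})$, with $j=\lceil(k^*-r)/2\rceil$.
\item[(b)] Let $\alpha$ and $j$ be as in Corollary~\ref{cor:main}(b). Over all real matrices with singular values in $[1,\kappa]$, the minimax error for $u^TA^{-1}b$ with $d^\alpha$ queries converges to $E_{2j}(1/x;K_\kappa)$, which satisfies \eqref{eq:indef}.
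\end{itemize}
\end{cor}

\noindent\textbf{Remark 4.} For large $\kappa$ and $\eps\to0$, the saving $1/j$ in the exponent is about $4/(\sqrt\kappa\log(1/\eps))$ for positive definite systems, and about $2/(\kappa\log(1/\eps))$ for general ones. Our error is additive on the scale $\|u\|_2\|b\|_2$. It differs from the guarantee of \cite{akp19}, which is relative to the largest coordinate of the solution.

\section{Proof of the main results}\label{sec:proofs}

The proofs are arranged as follows.
\begin{enumerate}
\item Section~\ref{sec:lemmas} establishes three lemmas for the lower bound.
\item Section~\ref{sec:pfupper} proves Proposition~\ref{prop:sparse} and Theorem~\ref{thm:upper}.
\item Section~\ref{sec:pflower} derives Theorem~\ref{thm:lower} from Proposition~\ref{prop:lift}.
\item Section~\ref{sec:pflift} proves Proposition~\ref{prop:lift}.
\item Section~\ref{sec:ref} states the standard results that we use.
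\end{enumerate}

\noindent\textbf{Notation.} Fix positive integers $n,R,j$. An \emph{edge} is a pair $\{a,b\}$ of distinct vertices in $[n]$. A \emph{mark} at the vertex $a$ is a triple $(a,s,\mathsf h)$ or $(a,s,\mathsf g)$ with $s\in[R]$. Let $\cI$ be the set of all edges and marks. The \emph{components} of $F\subseteq\cI$ are those of the graph formed by its edges on the vertices that it touches. Each mark belongs to the component of its vertex. We call $F$ \emph{even} if every vertex is touched by an even number of its elements. Summing degrees shows that each component of an even set has an even number of marks. A connected even set is \emph{critical} if it has at least four marks, or if it has two marks and at least $2j-1$ edges.

For $y=(y_a)_{a\in[n]}$ with $y_a\in\{\pm1\}^q$, define
\[
\phi_{\{a,b\}}(y)=y_a^TXy_b,\qquad \phi_{(a,s,\mathsf h)}(y)=h^Ty_a,\qquad \phi_{(a,s,\mathsf g)}(y)=g^Ty_a.
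\]
Let $c(F)=\EE\prod_{e\in F}\phi_e(y)$, where $y$ is uniformly distributed.

\subsection{Technical lemmas}\label{sec:lemmas}

The first lemma says that adaptivity costs at most one logarithm per degree.

\begin{lem}\label{lem:adapt}
Let $(Z_e)_{e\in\cI}$ be independent, with $|\cI|\ge2$. Let $\xi_e$ be a function of $Z_e$ with $\EE\xi_e=0$ and $|\xi_e|\le2$. A deterministic algorithm adaptively queries a fixed number of distinct variables $Z_e$, whose indices form the random set $J$. Let $\cF$ be a family of $\ell$-element subsets of $\cI$, at most $V$ of which are contained in any possible value of $J$. If $|a_F|\le1$ for all $F\in\cF$, then
\[
\EE\Big|\sum_{F\in\cF,\,F\subseteq J}a_F\prod_{e\in F}\xi_e\Big|\le\big(16\log(|\cI|+1)\big)^\ell\sqrt V.
\]
\end{lem}

\begin{proof}
Let $e_1,e_2,\ldots$ be the successive queries, and let $J_t=\{e_1,\ldots,e_t\}$. Put
\[
M_t=\sum_{F\in\cF,\,F\subseteq J_t}a_F\prod_{e\in F}\xi_e,\qquad V_t=|\{F\in\cF:F\subseteq J_t\}|,\qquad H=\max_t\frac{|M_t|}{\sqrt{V_t}},
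\]
with $0/0=0$. Let $p=2\log(|\cI|+1)\ge2$. It suffices to show that $\|H\|_{L^p}\le(8p)^\ell$ for all families and coefficients. We use induction on $\ell$. The case $\ell=0$ is clear.

Let $\ell\ge1$. For $e\in\cI$, define $M_t^e$, $V_t^e$ and $H^e$ in the same way from the family $\{F\setminus\{e\}:e\in F\in\cF\}$, with the inherited coefficients. Then
\[
M_t-M_{t-1}=\xi_{e_t}M^{e_t}_{t-1},\qquad V_t-V_{t-1}=V^{e_t}_{t-1}.
\]
The first $t-1$ answers determine $e_t$. Hence $M_t$ is a martingale with $M_0=0$, and $V_t$ is predictable. With $H^*=\max_eH^e$, we have
\[
(M_t-M_{t-1})^2\le4(H^*)^2(V_t-V_{t-1}).
\]
For $0\le i\le|\cI|$, consider the martingale $M_t^{(i)}=\sum_{s\le t}\mathbf 1\{V_s\le2^i\}(M_s-M_{s-1})$. Its squared increments sum to at most $4(H^*)^22^i$, so Theorem~\ref{thm:burk} gives
\[
\big\|\max_t|M_t^{(i)}|\big\|_{L^p}\le2p\,2^{i/2}\|H^*\|_{L^p}.
\]
If $2^{i-1}<V_t\le2^i$, then $M_t=M_t^{(i)}$. Therefore $H\le\sqrt2\max_i2^{-i/2}\max_t|M_t^{(i)}|$. The $L^p$ norm of a maximum of $k$ nonnegative variables is at most $k^{1/p}$ times the largest of their norms. We apply this to the maxima over $i$ and over $e$, and obtain
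\[
\|H\|_{L^p}\le2\sqrt2\,p\,(|\cI|+1)^{2/p}\max_e\|H^e\|_{L^p}\le8p\,(8p)^{\ell-1},
\]
because $(|\cI|+1)^{2/p}=\exp(1)<2\sqrt2$.
\end{proof}

\begin{lem}\label{lem:cancel}
Suppose that $X=\diag(x_1,\ldots,x_q)$ and that \eqref{eq:moments} holds. If $F$ has an odd number of $\mathsf g$-marks and $c(F)\ne0$, then $F$ is even and has a critical component.
\end{lem}

\begin{proof}
Changing the sign of a single vector $y_a$ shows that $F$ is even. By independence, $c(F)$ is the product of the values of $c$ on the components of $F$. Some component $F_0$ has an odd number of $\mathsf g$-marks. Suppose that it is not critical. Then it has one $\mathsf h$-mark, at a vertex $a$, one $\mathsf g$-mark, at a vertex $b$ that may equal $a$, and an edge set $G$ with $|G|\le2j-2$. We show that $c(F_0)=0$, which is a contradiction.

We have
\[
c(F_0)=\sum_{l,l'=1}^qh_lg_{l'}\,\EE\Big[y_{a,l}\,y_{b,l'}\prod_{e\in G}\phi_e(y)\Big].
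\]
Changing the sign of the $l$th coordinate of all the vectors leaves every edge factor unchanged. Hence the terms with $l\ne l'$ vanish.

For $l=l'$, the expectation is a polynomial of degree at most $|G|$ in $x_1,\ldots,x_q$. The law of $y$ is invariant under permutations of the $q$ coordinates. So the expectation equals $\Psi(x_l;(x_k)_{k\ne l})$, where $\Psi$ does not depend on $l$ and is symmetric in its last $q-1$ arguments. We can therefore write it as a polynomial in $x_l$ and the power sums
\[
\sum_{k\ne l}x_k^i=\tr X^i-x_l^i,\qquad i\ge1,
\]
of total degree at most $|G|$ when the $i$th power sum is given degree $i$. The traces do not depend on $l$. Thus the expectation equals $\psi(x_l)$ for one univariate polynomial $\psi$ of degree at most $2j-2$. By \eqref{eq:moments}, $c(F_0)=h^T\psi(X)g=0$.
\end{proof}

\begin{lem}\label{lem:count}
Let $J\subseteq\cI$ contain at most $m$ edges. Give a set with $s$ edges and $t$ marks the weight $\lambda^s\omega^t$, where $\lambda\ge1/n$ and $\omega>0$. Suppose that
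\[
\rho:=2m\lambda^2\le1/4,\qquad \sigma:=n(2R\omega)^2\le1/4.
\]
Then the even subsets of $J$ that have a critical component have total weight at most
\[
W:=C\big(\sigma\rho^j+\sigma^2\rho+\sigma^2/n\big).
\]
\end{lem}

\begin{proof}
We first count walks along the edges of $J$. A walk of odd length $\ell$ is determined by its oriented edges in positions $1,3,\ldots,\ell$, so there are at most $(2m)^{(\ell+1)/2}$ such walks. For even $\ell$ the last vertex must also be specified, so there are at most $n(2m)^{\ell/2}$. Since $1/\lambda\le n$, in both cases the number of walks times $\lambda^\ell$ is at most $n\rho^{\lceil\ell/2\rceil}$.

A \emph{marked walk} is a walk of length $\ell\ge0$ with a mark at each end, and we give it weight $\lambda^\ell\omega^2$. Each end has $2R$ possible marks. So the marked walks of length $\ell$ have total weight at most $\sigma\rho^{\lceil\ell/2\rceil}$. Summing over $\ell\ge0$, over $\ell\ge1$ and over $\ell\ge2j-1$ gives at most
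\[
2\sigma,\qquad 3\sigma\rho,\qquad 3\sigma\rho^j,
\]
respectively.

Consider a connected even set with $2k\ge2$ marks. Regard each mark as an edge from its vertex to one auxiliary vertex. The resulting multigraph has an Euler circuit. Cutting the circuit at the auxiliary vertex yields $k$ marked walks, which determine the set and whose weights multiply to its weight. Such sets thus have total weight at most $(2\sigma)^k$.

A connected even set without marks is determined by a closed walk of length $\ell\ge3$. If $\Gamma$ is the adjacency matrix of $J$, there are $\tr\Gamma^\ell\le(\tr\Gamma^2)^{\ell/2}\le(2m)^{\ell/2}$ such walks. Consequently, the total weight of all connected even subsets of $J$ is
\[
W_1\le\sum_{\ell\ge3}\rho^{\ell/2}+\sum_{k\ge1}(2\sigma)^k\le2.
\]
The critical sets are of three kinds: those with two marks, those with more marks and at least one edge, and those with no edge, which live on one vertex. Their total weight is
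\[
W_0\le3\sigma\rho^j+\sum_{k\ge2}k\,(3\sigma\rho)(2\sigma)^{k-1}+n\sum_{k\ge2}(\sigma/n)^k\le3\sigma\rho^j+36\sigma^2\rho+2\sigma^2/n.
\]
Weights multiply over components, so the sum in the statement is at most $W_0\exp(W_1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sparse} and Theorem~\ref{thm:upper}}\label{sec:pfupper}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
If $t\ge d$, both products are exact and cost $O(d^2)=O(td)$. Assume $t<d$ and $\|x\|_2=1$, and fix a row $i$. For the analysis, we regard all of $\hat z_0,\ldots,\hat z_S$ as drawn in advance, independently of $U$. The variable $A_{ik}/x_k$ has mean $z$ and second moment at most $\sum_kA_{ik}^2\le1$. Hence
\begin{equation}\label{eq:pilot}
\EE(\hat z_s-z)^2\le1/n_s,\qquad \EE\pi_s\le t(z^2+2/n_s).
\end{equation}
Given $\hat z_0,\ldots,\hat z_S$, the coordinate $\cS(x)_i$ has mean $z$ and variance
\[
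z^2\Big(\frac1{\pi_S}-1\Big)\le\frac1t\sum_{s=0}^S\frac{z^2}{\hat z_s^2+1/n_s}\le\frac1t\sum_{s=0}^S\big(2+2n_s(\hat z_s-z)^2\big).
\]
The last step uses $z^2\le2\hat z_s^2+2(\hat z_s-z)^2$. By \eqref{eq:pilot} and $S+1\le L$, we get $\var\cS(x)_i\le4L/t\le1/\tau$. The coordinates are independent, which gives the covariance bound.

Stage $s$ is run with probability $\EE\pi_{s-1}$. With probability $\EE\pi_S$ we also read row $i$, to compute $z$, and column $i$, to form $A\cS(x)$. Since $d\le n_S<2d$, the expected number of queries charged to $i$ is at most
\[
t+\sum_{s=1}^Sn_s\,t\Big(z^2+\frac2{n_{s-1}}\Big)+2d\,t\Big(z^2+\frac2{n_S}\Big)\le6dtz^2+5tL.
\]
As $\|Ax\|_2\le1$, the sum over $i$ is at most $6dt+5dtL\le C\tau d\log^2d$. By the alias method, each index $k$ can be drawn in constant time after $O(d)$ preprocessing. The number of operations is thus of the same order.
\end{proof}

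\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Part (a): Note that $\tau\ge1$. By Proposition~\ref{prop:sparse} and induction, $\EE x^{(\ell)}=A^\ell v$ and
\[
\EE\|x^{(2i+2)}\|_2^2\le\EE\|x^{(2i+1)}\|_2^2\le(1+d/\tau)\,\EE\|x^{(2i)}\|_2^2\le(1+d/\tau)^{i+1}.
\]
The law of total covariance and $\|A\|\le1$ then give
\[
\|\cov x^{(2i+2)}\|\le\|\cov x^{(2i+1)}\|\le\|\cov x^{(2i)}\|+\tau^{-1}(1+d/\tau)^i.
\]
If $\tau\ge d$, the estimator is exact. Otherwise,
\[
\var\hat\theta\le\|p\|_1^2\cdot\frac j\tau\Big(1+\frac d\tau\Big)^{j-1}\le\|p\|_1^2\cdot\frac jd\Big(\frac{2d}\tau\Big)^j=\frac{\eps^2}{12}.
\]
The expected cost is at most $Cj\tau d\log^2d$, and $(12j)^{1/j}\le12$. We apply Chebyshev's inequality to the error and Markov's inequality to the cost, each with failure probability $1/12$.

Part (b): Rescale so that $K\subseteq[-1,1]$. Let $p$ be a best approximant of degree at most $2j+r$, so that $\|f(A)-p(A)\|\le E_{2j+r}$. Write $p(x)=\sum_{\ell<r}c_\ell x^\ell+x^r\tilde p(x)$ with $\deg\tilde p\le2j$. The terms with $\ell<r$ can be evaluated exactly with at most one query. For $r=0,1,2$, the remaining term is respectively
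\[
u^T\tilde p(A)v,\qquad (Ae_i)^T\tilde p(A)v,\qquad (Ae_i)^T\tilde p(A)(Ae_{i'}).
\]
The columns $Ae_i$ and $Ae_{i'}$ have norm at most one and cost $d$ queries each. We apply Part (a) to $\tilde p$ with accuracy $\eps-E_{2j+r}$, and stop the computation if it exceeds its budget. If this accuracy exceeds $\|\tilde p\|_1$, the estimate zero suffices.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{sec:pflower}

\begin{proof}
Part (a): Let $k=2j-2+r$. By Theorem~\ref{thm:dual}, there are distinct points $z_0,\ldots,z_{k+1}\in K$ and weights $\nu_l$ such that
\[
\sum_l|\nu_l|=1,\qquad \sum_l\nu_lz_l^\ell=0\quad(0\le\ell\le k),\qquad \Delta:=\sum_l\nu_lf(z_l)>\eps.
\]
The weights depend continuously on the points, so we may take the points in the interior of $K$. Let $D=\diag(z_l)$, $u_0=(|\nu_l|^{1/2})_l$ and $v_0=(\mathrm{sign}(\nu_l)|\nu_l|^{1/2})_l$. Then $u_0$ and $v_0$ are orthonormal, and
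\begin{equation}\label{eq:witness}
u_0^TD^\ell v_0=0\quad(0\le\ell\le k),\qquad u_0^Tf(D)v_0=\Delta.
\end{equation}

Let $P$ be the orthogonal projection onto the complement of the first $r$ vectors in the list $(u_0,v_0)$. Let $X$ be the restriction of $PDP$ to the range of $P$, which we identify with $\RR^{2j}$. Set
\[
(h,g)=(u_0,v_0),\quad(PDu_0,v_0),\quad(PDu_0,PDv_0)\qquad\text{for } r=0,1,2.
\]
We verify \eqref{eq:moments}. For $r=0$ it is part of \eqref{eq:witness}. For $r\ge1$, let $\mathcal K_i$ be the span of $u_0,\ldots,D^iu_0$, which is orthogonal to $v_0$ when $i\le k$. If $x\in\mathcal K_i$ and $i<k$, then $Dx\perp v_0$, so $PDx=Dx-(u_0^TDx)u_0\in\mathcal K_{i+1}$. Hence $X^\ell h\in\mathcal K_{\ell+1}$ for $\ell\le2j-2$. For $r=1$, this vector is orthogonal to $g=v_0$, because $\ell+1\le k$. For $r=2$, we have $g^TX^\ell h=v_0^TDX^\ell h=0$, because $\ell+2\le k$.

Apply Proposition~\ref{prop:lift} with $n=d-r$, $\delta=1$ and a small constant $\eta$. Let $a_0=u_0^TDu_0$ and $b_0=v_0^TDv_0$. We define the input as follows.
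\begin{itemize}
\item[(i)] For $r=0$: $A=B$, $u=\hat h$, $v=\hat g$.
\item[(ii)] For $r=1$: $A=\begin{pmatrix}a_0&\hat h^T\\ \hat h&B\end{pmatrix}$, $u=e_1$, $v=0\oplus\hat g$.
\item[(iii)] For $r=2$: $A=\begin{pmatrix}a_0&0&\hat h^T\\0&b_0&\hat g^T\\ \hat h&\hat g&B\end{pmatrix}$, $u=e_1$, $v=e_2$.
\end{itemize}
If $u$ or $v$ has norm above one, we normalize it. On the event of Proposition~\ref{prop:lift}(a), an orthogonal change of basis brings $(A,u,v)$ within $C\eta$ of $(D\oplus X',u_0\oplus0,v_0\oplus0)$. In case (iii) this uses $u_0^TDv_0=0$.

The eigenvalues of $D\oplus X'$ belong to a fixed finite subset of the interior of $K$. Indeed, $X=D$ if $r=0$. If $r\ge1$, the spectrum of $X$ lies in the convex hull of the $z_l$, and $K$ is an interval. So the input is admissible when $\eta$ is small. Approximating $f$ by polynomials shows that $A\mapsto f(A)$ is uniformly continuous in the spectral norm on admissible matrices, with a modulus that does not depend on the dimension. For small $\eta$, we conclude that $u^Tf(A)v>\eps$ with probability $1-o(1)$.

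Replacing $\hat g$ by $-\hat g$ preserves admissibility and changes the sign of $u^Tf(A)v$. In case (iii), this is because the replacement conjugates $A$ by the reflection $e_2\mapsto-e_2$. An $\eps$-accurate algorithm therefore returns a positive number with probability at least $2/3-o(1)$ under the first law, and at most $1/3+o(1)$ under the second. Given the two vectors, each query to $A$ requires at most one query to $B$. Proposition~\ref{prop:lift}(c) now gives $Q_r(\eps)>n^{2-1/j}/\log^{11}n$.

For the claim about $u=v$, let $x_\pm=(\hat h\pm\hat g)/\sqrt2$. These vectors have norm at most $1+C\eta$, since $u_0\perp v_0$, and
\[
\hat h^Tf(B)\hat g=\tfrac12\big(x_+^Tf(B)x_+-x_-^Tf(B)x_-\big).
\]
Run an algorithm for quadratic forms a constant number of times on each rescaled vector $x_\pm$, and take medians. With probability at least $2/3$, this estimates the left side to within $(1+C\eta)^2\eps$. For small $\eta$ the estimate again reveals the sign, so the same bound follows up to a constant.

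Part (b): Use the construction for $r=0$, with any $\Delta>0$. Let $C_1=\max\{1,4/\Delta\}$, $c=1/C_1$ and $\delta=C_1\eps\in[d^{-1/2},1]$. For small $\eta$, Parts (a) and (b) of Proposition~\ref{prop:lift} show that, with probability $1-o(1)$,
\[
\hat h^Tf(B)\hat g=\delta\,\hat h^Tf(B)\bar g+\hat h^Tf(B)w\ge\tfrac34\delta\Delta-d^{-1/2}\ge2\eps.
\]
Normalizing the vectors divides this value by at most $(1+\eta)(1+2\eta)<2$. The sign argument above then gives $Q_0(\eps)>d^2(d\delta^2)^{-1/j}/\log^{11}d$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lift}}\label{sec:pflift}

Condition \eqref{eq:moments} is preserved by an orthogonal change of basis. It is also preserved when we subtract from $X$ a multiple of the identity, which can be added back to $B$ at the end. We may thus assume that $X$ is diagonal and has the eigenvalue zero. Let $C_0\ge1$ be a bound on all $|\phi_e(y)|$, depending only on $X,h,g$.

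\subsubsection{The construction}

Let $\eta_0\in(0,1]$ be a sufficiently small multiple of $\eta$, and set
\[
N=\lceil n^{1-1/(4j)}\rceil,\qquad R=\lceil\log^3n\rceil,\qquad \beta=\frac1{\eta_0\sqrt n},\qquad \gamma=\frac1{\sqrt N\log n}.
\]
For a sign $\theta\in\{\pm1\}$, define
\[
\mu_e(y,\theta)=\begin{cases}\beta\,\phi_e(y)&\text{if $e$ is an edge},\\ \gamma\,\phi_e(y)&\text{if $e$ is an $\mathsf h$-mark},\\ \theta\delta\gamma\,\phi_e(y)&\text{if $e$ is a $\mathsf g$-mark}.\end{cases}
\]
Let $y^1,\ldots,y^N$ be independent uniform copies of $y$, and fix signs $\theta_1,\ldots,\theta_N$. Given these, draw independent bits $Z_e\in\{\pm1\}$, $e\in\cI$, whose means are the sums $\sum_{i=1}^N\mu_e(y^i,\theta_i)$ truncated to $[-1,1]$. Put $B_{aa}=0$ and
\[
B_{ab}=\frac{\eta_0}{\sqrt n}Z_{\{a,b\}},\qquad \hat h_a=\frac{\log n}{R\sqrt n}\sum_{s=1}^RZ_{(a,s,\mathsf h)},\qquad \hat g_a=\frac{\log n}{R\sqrt n}\sum_{s=1}^RZ_{(a,s,\mathsf g)}.
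\]
The triple in the proposition is the one with all $\theta_i=1$. Taking all $\theta_i=-1$ gives the law of $(B,\hat h,-\hat g)$.

For each $e$, the terms $\mu_e(y^i,\theta_i)$ are independent and centered. They are bounded by $C_0\beta$ or $C_0\gamma$, and $N\beta^2+N\gamma^2\lesssim\log^{-2}n$. By Hoeffding's inequality and a union bound, there is a constant $c_1>0$ such that, for large $n$ and every fixed $T\subseteq[N]$,
\begin{equation}\label{eq:good}
\PP\Big(\max_{e\in\cI}\Big|\sum_{i\in T}\mu_e(y^i,\theta_i)\Big|>\frac14\Big)\le\exp(-c_1\log^2n).
\end{equation}

\subsubsection{Parts (a) and (b)}

Let $Y_i$ be the $n\times q$ matrix with rows $(y_a^i)^T$, and let $\Phi=n^{-1/2}(Y_1,\ldots,Y_N)$. With $\iota=N^{-1/2}(1,\ldots,1)^T\in\RR^N$, define
\[
\bar B=\Phi(I_N\otimes X)\Phi^T,\qquad \bar h=\Phi(\iota\otimes h),\qquad \bar g=\Phi(\iota\otimes g),\qquad w=\hat g-\delta\bar g.
\]
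Condition on $y^1,\ldots,y^N$, and assume that no mean is truncated. By \eqref{eq:good}, this holds with probability $1-o(1)$. Then $\hat h-\bar h$ and $w$ have independent centered coordinates, with variances at most $\log^2n/(nR)\le1/(n\log n)$. Their norms therefore tend to zero in probability. Since $w$ is conditionally independent of $(B,\hat h)$, Chebyshev's inequality gives Part (b).

Above the diagonal, the entries of $B-\bar B$ are conditionally independent, centered and bounded by $2\eta_0/\sqrt n$. The diagonal entries equal $-N\tr(X)/n=o(1)$. By Theorem~\ref{thm:rm}(i), $\|B-\bar B\|\le C\eta_0+o(1)\le\eta/2$ with probability $1-o(1)$.

As $Nq=o(n)$, Theorem~\ref{thm:rm}(ii) and the polar decomposition give a matrix $\Phi_0$ with orthonormal columns such that $\|\Phi-\Phi_0\|\to0$ in probability. Let $O_1$ be an orthogonal $N\times N$ matrix with first column $\iota$. Complete $\Phi_0(O_1\otimes I_q)$ to an orthogonal $n\times n$ matrix $O$. The matrix $O_1\otimes I_q$ commutes with $I_N\otimes X$. Hence, up to errors that tend to zero in probability,
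\[
O^T\bar BO=X\oplus\cdots\oplus X\oplus0,\qquad O^T\bar h=h\oplus0,\qquad O^T\bar g=g\oplus0.
\]
Since zero is an eigenvalue of $X$, Part (a) follows.

\subsubsection{Part (c)}

By fixing its randomness, we may assume that the algorithm is deterministic. We let it read all mark bits first, and then exactly $m$ distinct edge bits, where $m\le n^2(n\delta^2)^{-1/j}/\log^{11}n$. Let $J$ be the set of indices read. We change the signs $\theta_i$ from $1$ to $-1$ one at a time, and we bound the total variation distance between the laws of the transcript at each step.

Fix a step $i$, and condition on all $y^{i'}$ with $i'\ne i$. Put $b_e=\sum_{i'\ne i}\mu_e(y^{i'},\theta_{i'})$. By \eqref{eq:good}, we may assume $\max_e|b_e|\le1/4$, at a cost of $\exp(-c_1\log^2n)$. For large $n$, no truncation then occurs for any value of $y^i$.

Let $\PP_0$ be the law under which the bits are independent with means $b_e$, and put $\xi_e=Z_e/(1+b_eZ_e)$. Then $\EE_0\xi_e=0$ and $|\xi_e|\le2$. Increasing the mean of $Z_e$ by $\mu$ multiplies its probability mass function by $1+\mu\xi_e$. So when $\theta_i=\theta$, the transcript has the likelihood ratio
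\[
L_\theta=\EE_y\prod_{e\in J}\big(1+\mu_e(y,\theta)\xi_e\big)=\sum_{F\subseteq J}(\theta\delta)^{t_{\mathsf g}(F)}\beta^{s(F)}\gamma^{t(F)}c(F)\prod_{e\in F}\xi_e
\]
with respect to $\PP_0$. Here $s(F)$, $t(F)$ and $t_{\mathsf g}(F)$ are the numbers of edges, marks and $\mathsf g$-marks in $F$. The conditional total variation distance is $\frac12\EE_0|L_1-L_{-1}|$. Only sets with $t_{\mathsf g}(F)$ odd and $c(F)\ne0$ contribute to it. By Lemma~\ref{lem:cancel}, these sets are even and have a critical component.

Let $\Lambda=16C_0\log(|\cI|+1)$, $\lambda=(2\Lambda\beta)^2\ge1/n$ and $\omega=(2\Lambda\gamma)^2$. Since $\Lambda\lesssim\log n$, the parameters of Lemma~\ref{lem:count} satisfy
\begin{equation}\label{eq:sizes}
\rho\lesssim\frac{m\log^4n}{n^2}\le\frac{(n\delta^2)^{-1/j}}{\log^7n},\qquad \sigma\lesssim\frac{n\log^6n}{N^2}.
\end{equation}
Both tend to zero, so that lemma applies to every possible value of $J$. In particular, $J$ contains at most $W\lambda^{-s}\omega^{-t}$ contributing sets with $s$ edges and $t$ marks. Their coefficients in $\frac12(L_1-L_{-1})$ are at most $\delta\beta^s\gamma^tC_0^{s+t}$ in absolute value. We apply Lemma~\ref{lem:adapt} to each pair $(s,t)$ and obtain
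\[
\frac12\EE_0|L_1-L_{-1}|\le\delta\sum_{s,t\ge0}(\Lambda\beta)^s(\Lambda\gamma)^t\sqrt{W\lambda^{-s}\omega^{-t}}=\delta\sqrt W\sum_{s,t\ge0}2^{-s-t}=4\delta\sqrt W.
\]

Summing over the $N$ steps, the total distance is at most $N\exp(-c_1\log^2n)+4N\delta\sqrt W$. The first term tends to zero. For the second, \eqref{eq:sizes} and $\delta\le1$ give $\delta^2(\rho+1/n)\lesssim n^{-1/j}$, while $n^2/N^2\le n^{1/(2j)}$. Therefore
\[
N^2\delta^2W\lesssim n\delta^2\rho^j\log^6n+\delta^2\Big(\rho+\frac1n\Big)\frac{n^2\log^{12}n}{N^2}\lesssim(\log n)^{6-7j}+n^{-1/(2j)}\log^{12}n,
\]
which also tends to zero. This completes the proof.\qed

\subsection{Reference material}\label{sec:ref}

\begin{thmx}\label{thm:burk}
For a real martingale $(M_t)$ with $M_0=0$ and for $p\ge2$,
\[
\big\|\max_t|M_t|\big\|_{L^p}\le p\,\Big\|\Big(\sum_t(M_t-M_{t-1})^2\Big)^{1/2}\Big\|_{L^p}.
\]
\end{thmx}

This combines the square function inequality with constant $p-1$ \citep{bur88} with Doob's maximal inequality.

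\begin{thmx}\label{thm:dual}
For distinct $z_0,\ldots,z_{k+1}\in K$, let $\nu_l$ be proportional to $\prod_{l'\ne l}(z_l-z_{l'})^{-1}$, normalized so that $\sum_l|\nu_l|=1$. Then $\sum_l\nu_lz_l^\ell=0$ for $0\le\ell\le k$. Moreover, $E_k(f;K)$ is the maximum of $|\sum_l\nu_lf(z_l)|$ over all such choices of points.
\end{thmx}

This is a form of Chebyshev's alternation theorem; see \citet[Chapter 3]{che66}.

\begin{thmx}\label{thm:rm}
(i) Let $G$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent, centered and bounded by $b$. Then $\|G\|\le Cb\sqrt n$ with probability at least $1-4\exp(-n)$.

(ii) Let $Y$ be an $n\times k$ matrix of independent uniform signs, with $k=o(n)$. Then $\|n^{-1}Y^TY-I\|\to0$ in probability.
\end{thmx}

These follow from Corollary 4.4.8 and Theorem 4.6.1 of \cite{ver18}.

\end{document}
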